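\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\delta}

\begin{document}

\begin{center}
{\Large\bf On asymptotic stability\\[6pt] of the Bogomolny--Prasad--Sommerfield monopole}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\begin{abstract}
We prove that the Bogomolny--Prasad--Sommerfield monopole of the $SU(2)$ Yang--Mills--Higgs equations is asymptotically stable under small spherically symmetric magnetic perturbations in the energy space. The local energy of the perturbation is integrable in time and tends to zero, and its Higgs component scatters to a free wave. No spectral hypothesis is imposed, and no spatial decay beyond finite energy is required. The Coulomb tail of the Higgs field traps infinitely many oscillations of the gauge field. We show that all of them radiate by an explicit identity, which takes the place of the Fermi Golden Rule at all frequencies at once.
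\end{abstract}

\section{Introduction}

The subject of this paper is the long time behaviour of real solutions to the system
\begin{equation}\label{YMH}
\ddot w-w''+\frac{w(w^2-1)}{r^2}+\phi^2w=0,\qquad
\ddot\phi-\phi''-\frac2r\phi'+\frac{2w^2}{r^2}\phi=0,\qquad r>0,
\end{equation}
with $w(t,0)=1$ and $\phi(t,\infty)=1$. Dots and primes denote derivatives in $t$ and $r$. The system arises from the $SU(2)$ Yang--Mills--Higgs equations in $\R^{1+3}$, which are the nonabelian gauge version of the relativistic Ginzburg--Landau equation. One passes to the Prasad--Sommerfield limit of vanishing Higgs self-coupling and takes the spherically symmetric magnetic fields
$$
A^a_0=0,\qquad A^a_j=\epsilon_{ajk}\frac{x^k}{r^2}\,(1-w),\qquad \phi^a=\frac{x^a}{r}\,\phi,\qquad r=|x|.
$$
In this limit the monopole of 't~Hooft and Polyakov \cite{tH,Po} becomes the explicit stationary solution \cite{Bo,PS}
\begin{equation}\label{BPS}
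W(r)=\frac r{\sinh r},\qquad \Phi(r)=\coth r-\frac1r,
\end{equation}
called the BPS monopole. We write
\begin{equation}\label{pert}
w=W+u,\qquad \phi=\Phi+\vp,\qquad \vp=\frac{\sqrt2\,v}{r},\qquad y=(u,v),\qquad Y=(y,\dot y),
\end{equation}
and measure the perturbation in the energy norm
$$
\|Y\|_\cX^2=\int_0^\infty\big(|\dot y|^2+|y'|^2+u^2\big)\,dr .
$$

Kinks, vortices and monopoles are the basic topological solitons of relativistic field theory in one, two and three space dimensions. For each of them one would like to know that small oscillations of the soliton are carried away by radiation. For the kinks of a class of Ginzburg--Landau equations this was proved by Kopylova and Komech \cite{KK11,KKm11}. Their argument in \cite{KK11} uses the Fermi Golden Rule \cite{Si,SW}, a condition which says that the internal mode of the kink is coupled to the continuous spectrum. The eigenfunction expansion behind that condition was justified in \cite{KK14} by means of M.~Krein's transformation, which applies there because the energy operator is positive and has a spectral gap.

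For the monopole the energy operator is nonnegative, but the gap is absent, since the Higgs component $v$ is massless. The gauge component $u$ has mass one and moves in the attractive Coulomb potential $-2/r$. If it were decoupled from $v$, it would have infinitely many internal modes accumulating at the threshold. In addition, the nonlinearity is quadratic, and a finite energy perturbation of $\phi$ may decay more slowly than the Coulomb potential.
\medskip

We prove the following. Let $\de=\|Y(0)\|_\cX$ be small.
\medskip\\
$\bullet$ The linearized operator has no eigenvalues. More generally, no nonzero frequency admits a mode without Higgs radiation.
\medskip\\
$\bullet$ The solution is global and satisfies
\begin{equation}\label{ILED}
\int_\R\int_0^\infty\frac{|\dot y|^2+|y'|^2+u^2}{(1+r)^2}\,dr\,dt\le C\de^2 .
\end{equation}
$\bullet$ The main result, Theorem \ref{main}, is the asymptotic stability of the monopole: for every $R>0$,
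\begin{equation}\label{AS}
\int_0^R\big(|\dot y|^2+|y'|^2+u^2\big)\,dr\to0,\qquad t\to\pm\infty .
\end{equation}
Moreover, $v$ approaches a free wave in the global energy norm.
\medskip

The convergence (\ref{AS}) cannot hold with $R=\infty$ for a nonzero perturbation, because the energy is conserved. We do not treat nonsymmetric perturbations or a positive Higgs self-coupling, and we do not describe the asymptotic form of the massive radiation.
\medskip

The proof uses no eigenfunction expansion. It has three ingredients.

The first is the identity (\ref{ID}). It combines the dilation multiplier for $v$ with the Wronskian of $u$ and $v$, weighted by $W$. The equations for the monopole make all terms mixing $u$ and $v$ cancel, and the remaining quadratic form is positive. Hence the flux of the Higgs field through a large sphere controls both components inside the sphere. This flux is then bounded by integration along characteristics.

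The second ingredient controls $u$ far from the core. The usual Morawetz estimate fails there, since the Coulomb force is attractive. We use a momentum identity with the opposite sign: the force drives the trapped field into the core, so the integral of the force is bounded by the field in the core. The force created by the perturbation of the Higgs field is also attractive, up to errors which are small because the two fields travel at different speeds.

The third ingredient overcomes a loss of one derivative. The first identity bounds $u$ in the core only in $L^2$, while the momentum flux involves $u'$ and $\dot u$. We therefore replace the derivative in the momentum by a finite difference. The resulting error is small at large distances and is absorbed by the usual Morawetz estimate.
\medskip

We now describe earlier work. The static theory of monopoles is presented in \cite{JT}. Global existence for the Yang--Mills--Higgs equations is due to Eardley and Moncrief \cite{EM}, and the slow motion of monopoles was analysed by Stuart \cite{St}. The relaxation of an excited BPS monopole in the class (\ref{YMH}) was observed numerically by Fodor and R\'acz \cite{FR}, who found long-lived oscillations decaying like $t^{-5/6}$. Forg\'acs and Volkov \cite{FV} explained this in the linear approximation by an infinite sequence of resonances; see also Russell and Schroers \cite{RS}. We know of no previous proof of nonlinear asymptotic stability for a monopole. For the degree-one vortex of the abelian Higgs model, see the recent work of L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{LPPSS}. For recent progress on kinks, see \cite{CLY}.

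The scheme of proving asymptotic stability in local energy norms through virial estimates is that of Kowalczyk, Martel and Mu\~noz \cite{KMM}, and of the same authors with Van Den Bosch \cite{KMMV}. The multiplier in Lemma \ref{lmor} is of the type introduced by Morawetz \cite{Mo}. The idea of adding to a dilation a term which couples two channels, so as to produce the Fermi Golden Rule, appears in the positive commutator method of Bach, Fr\"ohlich, Sigal and Soffer \cite{BFSS}. Our momentum identity is a time-dependent relative of the classical formula which expresses the density of a bound state at the origin through the mean force; see \cite{QR}.
\medskip

Section 2 sets up the Hamilton equations for the perturbation. Section 3 contains the identity for the coupling of the two fields. In Section 4 we estimate the Higgs radiation, and in Section 5 the massive field. The main theorem is proved in Section 6. Appendix A treats the Cauchy problem, and Appendix B an elementary integral.

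\section{Hamilton equations for the perturbation}

\subsection{Phase space}

Let $\cV$ be the Hilbert space of real pairs $y=(u,v)$ on $[0,\infty)$ with $y(0)=0$ and
$$
\|y\|_\cV^2=\int_0^\infty(|y'|^2+u^2)\,dr<\infty .
$$
The phase space is $\cX=\cV\oplus L^2(\R_+,\R^2)$. For $y\in\cV$ we have
\begin{equation}\label{pt}
|y(r)|\le r^{1/2}\|y\|_\cV,\qquad |u(r)|\le\|y\|_\cV,\qquad |\vp(r)|\le \sqrt2\,r^{-1/2}\|y\|_\cV .
\end{equation}
We shall often use Hardy's inequality with a bounded nonincreasing weight $\mu\ge0$:
\begin{equation}\label{hardy}
\int_0^\infty\mu\,\frac{h^2}{r^2}\,dr\le4\int_0^\infty\mu\,h'^2\,dr,\qquad h(0)=0 .
\end{equation}
The Hamilton functional of (\ref{YMH}) is
$$
\cE=\int_0^\infty\Big[\dot w^2+w'^2+\frac{r^2}2(\dot\phi^2+\phi'^2)+\frac{(1-w^2)^2}{2r^2}+w^2\phi^2\Big]dr .
$$
It is finite for all $Y\in\cX$.

\subsection{Linearization at the monopole}

The functions (\ref{BPS}) satisfy
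\begin{equation}\label{bog}
W'=-\Phi W,\qquad r^2\Phi'=1-W^2,\qquad W''=\Big(\Phi^2+\frac{W^2-1}{r^2}\Big)W .
\end{equation}
Substituting (\ref{pert}) into (\ref{YMH}), we get
\begin{equation}\label{sys}
\ddot y+\cL y=f,\qquad \cL=-\frac{d^2}{dr^2}+M,\qquad M=\begin{pmatrix}V_1&c\\ c&V_2\end{pmatrix},
\end{equation}
where
\begin{equation}\label{pot}
V_1=\Phi^2+\frac{3W^2-1}{r^2},\qquad V_2=\frac{2W^2}{r^2},\qquad c=\frac{2\sqrt2\,W\Phi}{r},
\end{equation}
and the components of $f$ are
$$
f_1=-\frac{3Wu^2+u^3}{r^2}-2\Phi\vp u-\vp^2w,\qquad
f_2=-\frac{\sqrt2}r\big(\Phi u^2+(2Wu+u^2)\vp\big).
$$
The matrix $M-2/r^2$ is bounded. As $r\to\infty$, we have $V_1=1-2/r+O(e^{-r})$, while $V_2$ and $c$ decay exponentially. By (\ref{pt}),
\begin{equation}\label{fb}
|f|\le C_R\|y\|_\cV\,r^{-3/2}|y|\qquad\text{for}\quad 0<r\le R,\quad\|y\|_\cV\le1 .
\end{equation}

The linearized equation has the Hamilton form $\dot Y=JBY$, with the standard symplectic matrix $J$ and the energy operator $B=\operatorname{diag}(\cL,1)$. Put $g=\sqrt2\,W/r$. Then (\ref{bog}) gives the factorization
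$$
\cL=\cD^*\cD,\qquad \cD y=\big(u'+\Phi u+gv,\ \ v'-v/r+gu\big).
$$

\begin{lemma}\label{lco}
The norms $\|\cD y\|_{L^2}$ and $\|y\|_\cV$ are equivalent on $\cV$.
\end{lemma}

\begin{proof}
The operator $\cD:\cV\to L^2$ is bounded by (\ref{hardy}). By density of test functions, $\|\cD y\|^2_{L^2}=\int(|y'|^2+y\cdot My)\,dr$. This form equals
$$
\|y\|^2_\cV+2\int_0^1r^{-2}|y|^2dr
$$
plus a weakly continuous form on $\cV$. So it suffices to show that $\cD$ is injective.

Let $\cD y=0$ and $a=u/W$. Then $a'=-\vp$ and $\vp'=-V_2a$. Hence
$$
a''=V_2a,\qquad a(0)=0,\qquad a'(\infty)=0 .
$$
Since $V_2>0$, the function $a$ is convex where it is positive. If $a(r_0)>0$, it follows that $a'(r)\ge a(r_0)/r_0$ for all $r\ge r_0$, which is impossible. The same applies to $-a$. Thus $a=0$ and $y=0$.
\end{proof}

\subsection{Bogomolny variables}

The map $(y,\dot y)\mapsto(\cD y,\dot y)$ plays the part of Krein's transformation in \cite{KK14}: it makes the linearized generator skew-symmetric. It has an exact nonlinear version. Following Bogomolny \cite{Bo}, set
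\begin{equation}\label{PQ}
P=w'+\phi w,\qquad Q=\frac{r^2\phi'-1+w^2}{\sqrt2\,r},\qquad\text{so that}\qquad
(P,Q)=\cD y+\Big(\vp u,\frac{u^2}{\sqrt2\,r}\Big).
\end{equation}
Let $e=\dot u^2+\dot v^2+P^2+Q^2$. The density of $\cE$ equals $e+(\phi(1-w^2))'$, and hence $\cE=1+\int e\,dr$. The $L^2$ norm of the last vector in (\ref{PQ}) is at most $C\|y\|_\cV^2$. Therefore Lemma \ref{lco} gives
\begin{equation}\label{coe}
C^{-1}\|Y\|_\cX^2\le\cE-1\le C\|Y\|^2_\cX\qquad\text{for small }\|Y\|_\cX .
\end{equation}
With $\gamma=\sqrt2\,w/r$, equations (\ref{YMH}) imply
\begin{align*}
\ddot u&=P'-\phi P-\gamma Q,&\dot P&=\dot u'+\phi\dot u+\gamma\dot v,\\
\ddot v&=Q'+Q/r-\gamma P,&\dot Q&=\dot v'-\dot v/r+\gamma\dot u .
\end{align*}
Consequently,
\begin{equation}\label{flux}
\dot e=2(\dot uP+\dot vQ)' .
\end{equation}

\subsection{Global solutions}

By a \emph{solution} on a time interval we mean $Y=(y,\dot y)$ which is continuous with values in $\cX$, satisfies (\ref{sys}) in distributions for $r>0$, and has $r^{-3/2}y\in L^2_{loc}(dt;L^2(dr))$. In Appendix A we check that the Cauchy problem is locally well posed in this class, with existence time depending only on $\|Y(0)\|_\cX$, and that $\cE$ is conserved. Together with (\ref{coe}) and continuity in time, this gives the following.

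\begin{pro}\label{pglob}
If $\de=\|Y(0)\|_\cX$ is sufficiently small, then the solution is global and unique, and $\|Y(t)\|_\cX\le C\de$ for all $t\in\R$.
\end{pro}

In Sections 4--6 we consider such a solution. Since $\Phi(1)>0.3$, we may assume by (\ref{pt}) that
\begin{equation}\label{phi}
1/4\le\phi\le2\qquad\text{for } r\ge1 .
\end{equation}
The letter $C$ denotes absolute constants, and dependence on a parameter is shown by a subscript.

\begin{remark}\rm
The multiplier identities below, as well as (\ref{flux}), hold for these solutions without extra smoothness. In the region $r>0$ they follow by mollification in $r$, since $\ddot y-y''$ is continuous there. They extend to $r=0$ by a cutoff on $[\epsilon,2\epsilon]$. For our multipliers the resulting error is at most
$$
C\int_0^T\int_\epsilon^{2\epsilon}\big(|\dot y|^2+|y'|^2+r^{-2}|y|^2\big)\,dr\,dt,
$$
which tends to zero with $\epsilon$. A cutoff at infinity is removed in the same way.
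\end{remark}

\section{Coupling of the two fields}

Put $\alpha=2\sqrt2\,W$. By (\ref{bog}) and (\ref{pot}),
\begin{equation}\label{alpha}
\alpha'=-rc,\qquad\alpha''=(V_1-V_2)\alpha,\qquad\alpha c=\frac{8W^2\Phi}r .
\end{equation}
Define
\begin{align*}
\cI&=2r\dot vv'+\alpha(u\dot v-\dot uv),\\
\cJ&=r(\dot v^2+v'^2-V_2v^2)+\alpha(uv'-u'v)+\alpha'uv,\\
U&=-(rV_2)'-\alpha c=\frac{2W^2}{r^2}\,(1-2r\Phi).
\end{align*}

\begin{lemma}\label{lid}
If $\ddot y+\cL y=f$, then
\begin{equation}\label{ID}
\dot\cI-\cJ'+\dot v^2+v'^2+Uv^2+\frac{8W^2\Phi}r\,u^2=(2rv'+\alpha u)f_2-\alpha vf_1 .
\end{equation}
\end{lemma}

\begin{proof}
The second equation, multiplied by $2rv'$, gives
$$
\partial_t(2r\dot vv')-\big(r(\dot v^2+v'^2-V_2v^2)\big)'+\dot v^2+v'^2-(rV_2)'v^2+2rc\,uv'=2rv'f_2 .
$$
Now multiply the second equation by $\alpha u$ and the first by $\alpha v$, and subtract:
$$
\partial_t\big(\alpha(u\dot v-\dot uv)\big)-\alpha(uv'-u'v)'-\alpha(V_1-V_2)uv+\alpha c(u^2-v^2)=\alpha(uf_2-vf_1).
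$$
Here
$$
-\alpha(uv'-u'v)'=-\big(\alpha(uv'-u'v)+\alpha'uv\big)'+2\alpha'uv'+\alpha''uv .
$$
We add the two identities. The terms with $uv'$ cancel by the first relation in (\ref{alpha}), and those with $uv$ by the second.
\end{proof}

The potential $U$ changes sign, but its negative part is small.

\begin{lemma}\label{lpos}
If $v\in H^1(0,R)$ and $v(0)=0$, then
$$
\int_0^R(v'^2+Uv^2)\,dr\ge\frac16\int_0^Rv'^2dr .
$$
\end{lemma}

\begin{proof}
We have $v(r)^2\le r\int_0^Rv'^2$ for $r\le R$. It remains to use the bound
\begin{equation}\label{barg}
\int_0^\infty r\max(-U,0)\,dr<\frac56,
\end{equation}
which is checked in Appendix B.
\end{proof}

The next statement is the linear form of the damping mechanism. It is not needed for the nonlinear estimates, which use (\ref{ID}) directly.

\begin{cor}
Let $\omega\in\R\setminus\{0\}$, and let $y$ solve $\cL y=\omega^2y$ on $(0,\infty)$ with $y\in H^1(0,1)$ and $y(0)=0$. Assume that $v\in H^1(\R_+)$ and that $u,u'$ grow at most polynomially at infinity. Then $y=0$. In particular, the selfadjoint operator $\cD^*\cD$ in $L^2$ has no eigenvalues.
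\end{cor}

\begin{proof}
Apply (\ref{ID}) with $f=0$ to $y(r)\cos\omega t$, and integrate over a period and over $0<r<R$. There is a sequence $R\to\infty$ along which $R(v'^2+v^2)(R)\to0$. Then $\cJ(R)\to0$, and Lemma \ref{lpos} gives $u=v=0$. This excludes positive eigenvalues. Zero is excluded by Lemma \ref{lco}.
\end{proof}

\section{Radiation of the Higgs field}

Fix $T>0$. We write $\iint$ for the integral over $0<t<T$, $r>0$, and $\|\cdot\|$ for the corresponding $L^2$ norm. With $v_*=\max(-v,0)$, we set
\begin{equation}\label{N}
N_1=\iint\frac{1+v_*}{(1+r)^2}\,u^2,\qquad
N_2=\iint\frac{\dot v^2+v'^2}{(1+r)^2},\qquad
N_3=\iint\frac{u'^2}{(1+r)^{5/4}},
\end{equation}
and
$$
N=N_1+N_2+N_3,\qquad K_\rho=\iint_{r<\rho+2}u^2 .
$$
All these quantities are finite. Our goal is the bound $N\le C\de^2$, uniformly in $T$.

\subsection{Flux through null lines}

\begin{lemma}\label{lnull}
For every segment of a line $r=s\pm t$ contained in the region $r\ge1$, the integral of $u^2\,dt$ over the segment is at most $C\de^2$.
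\end{lemma}

\begin{proof}
By continuity of $u$, it is enough to consider almost every $s$. From (\ref{flux}),
$$
\frac d{dt}\int_{s\pm t}^\infty e\,dr=\mp\big[(P\pm\dot u)^2+(Q\pm\dot v)^2\big]_{r=s\pm t}.
$$
So the $L^2$ norm of $P\pm\dot u$ on the segment is at most $C\de$. Parametrize the segment by $r$. Since $P=u'+\phi u+gv$, the derivative of $u$ along the segment satisfies
$$
\frac{du}{dr}+\phi u=(P\pm\dot u)-gv .
$$
The right hand side has $L^2$ norm at most $C\de$, because $g$ decays exponentially. Multiply by $u$ and integrate, using (\ref{phi}) and the bound $|u|\le C\de$ at the endpoints. The lemma follows.
\end{proof}

\subsection{Integration along characteristics}

The equation for $v$ can be written as $\ddot v-v''=-S$, where
$$
S=\frac{\sqrt2}r\,\phi u^2+S_0,\qquad S_0=\frac{\sqrt2}r\,(2W\phi u+W^2\vp).
$$
For $r\ge1$ the first term of $S$ is nonnegative, and
\begin{equation}\label{S0}
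|S_0|\le Ce^{-r}(|u|+|v|/r)\le C\de e^{-r}.
\end{equation}
Let $v_\pm=\dot v\pm v'$. We integrate the equation for $v_+$ from time $0$ and the equation for $v_-$ from time $T$. For $0\le t\le T$ and almost all $r\ge1$ this gives
\begin{equation}\label{char}
v_+=F_+(r+t)-I_+,\qquad v_-=F_-(r-t)+I_- ,
\end{equation}
where
$$
I_+=\int_0^tS(t-s,r+s)\,ds,\qquad I_-=\int_0^{T-t}S(t+s,r+s)\,ds .
$$
Here $F_+(x)=v_+(0,x)$ and $F_-(x)=v_-(T,x+T)$ are extended by zero to $\R$, so that $\|F_\pm\|_{L^2(\R)}\le C\de$. Lemma \ref{lnull} and (\ref{S0}) imply
\begin{equation}\label{Ipm}
-C\de e^{-r}\le I_\pm\le C\de/r .
\end{equation}

For $r\ge1$ we split the force exerted by the Higgs field as follows:
\begin{equation}\label{split}
\phi'=k+\varrho,\qquad k=\Phi'+\frac{\sqrt2\,v_*}{r^2},\qquad
\varrho=\sqrt2\,\Big(\frac{v'}r-\frac{\max(v,0)}{r^2}\Big).
\end{equation}
By (\ref{bog}) and (\ref{pt}),
\begin{equation}\label{k}
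C^{-1}\frac{1+v_*}{(1+r)^2}\le k\le C\frac{1+v_*}{(1+r)^2}\le Cr^{-3/2},\qquad r\ge1 .
\end{equation}

\begin{lemma}\label{lrad}
i) For almost every $r\ge1$,
\begin{equation}\label{rad}
\int_0^T(\dot v^2+v'^2)(t,r)\,dt\le C\de^2+C(\de^2+e^{-r})N .
\end{equation}
ii) For $|\sigma|\le1$,
\begin{equation}\label{force}
\iint_{r\ge1,\ r+\sigma\ge1}|\varrho(t,r)|\,u^2(t,r+\sigma)\le C\de(\de^2+N_1).
\end{equation}
\end{lemma}

\begin{proof}
{\it i)} By the Cauchy--Schwarz inequality, Lemma \ref{lnull} and (\ref{S0}),
$$
I_\pm^2(t,r)\le C(\de^2+e^{-r})\int\Big(\frac{u^2}{\tilde r^2}+\frac{v^2}{\tilde r^4}\Big)ds,\qquad\tilde r=r+s,
$$
where the integral is over the null segment defining $I_\pm$. As $t$ varies, these segments cover a part of the strip $0<t<T$, $\tilde r>1$ exactly once. Hence (\ref{hardy}) gives
$$
\int_0^TI_\pm^2\,dt\le C(\de^2+e^{-r})(N_1+N_2),
$$
and (\ref{rad}) follows from (\ref{char}).
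\medskip\\
{\it ii)} We have $2v'=F_+(r+t)-F_-(r-t)-I_+-I_-$. Put $F=|F_+(r+t)|+|F_-(r-t)|$. Then (\ref{Ipm}) gives
$$
|v'|\le F+C\de/r,\qquad v'\le F+C\de e^{-r}.
$$
We integrate the second inequality from $r=1$ and obtain
$$
v(t,r)\le C\de+r\,m(t),\qquad m(t)=\sup_{R>0}\frac1R\int_0^R\big(|F_+(s+t)|+|F_-(s-t)|\big)ds .
$$
The Hardy--Littlewood maximal theorem gives $\|m\|_{L^2(\R)}\le C\de$. Thus
\begin{equation}\label{rho}
|\varrho|\le C\de\, r^{-2}+Cr^{-1}(F+m).
\end{equation}

Let $u_\sigma(t,r)=u(t,r+\sigma)$, and take all norms over the region in (\ref{force}). The functions $F_\pm(r\pm t)$ are constant on null lines, so Lemma \ref{lnull} gives $\|Fu_\sigma\|\le C\de^2$. Also $\|mu_\sigma\|\le C\de^2$, since $\int u^2dr\le C\de^2$. Finally, $\|u_\sigma/r\|^2\le CN_1$. By (\ref{rho}), the integral in (\ref{force}) is at most $C\de N_1+C\de^2N_1^{1/2}$, which implies the claim.
\end{proof}

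\subsection{Damping in the core}

We now combine the radiation bound with the identity of Section 3.

\begin{pro}\label{pFGR}
For $\rho\ge4$ and $R\ge\rho+2$,
\begin{equation}\label{FGR}
N_2+K_\rho\le C_\rho\Big[C_R\,\de^2+\big(C_R\,\de+e^{-R/2}\big)N\Big].
\end{equation}
\end{pro}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,R]$ and to $0$ on $[R+1,\infty)$, with $|\chi'|\le2$. We multiply (\ref{ID}) by $\chi$ and integrate. Since $\chi$ is an average of indicator functions of intervals $(0,s)$, Lemma \ref{lpos} yields
\begin{multline*}
\iint\chi\Big(\dot v^2+\frac16v'^2+\frac{8W^2\Phi}ru^2\Big)\\
\le 2\sup_t\int\chi|\cI|\,dr+\iint|\chi'||\cJ|+C\iint\chi\,|f|\,(r|v'|+|y|).
\end{multline*}
The first term on the right is at most $C_R\de^2$. By (\ref{fb}) and (\ref{hardy}), the third is at most $C_R\de N$.

In the second term, (\ref{rad}) bounds the contribution of $r(\dot v^2+v'^2)$ by
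$$
CR\de^2+CR(\de^2+e^{-R})N .
$$
Every other term of $\cJ$ contains a factor $W$ or $W'$, which is $O(Re^{-R})$ on the support of $\chi'$. The weights in (\ref{N}) are polynomial, so these terms contribute at most $Ce^{-R/2}N$. Therefore
$$
\iint_{r<R}\Big(\dot v^2+v'^2+\frac{W^2\Phi}ru^2\Big)\le C_R\de^2+(C_R\de+Ce^{-R/2})N .
$$
The function $W^2\Phi/r$ has a positive lower bound on $(0,\rho+2]$. So the last inequality controls $K_\rho$ and the part $r<R$ of $N_2$. The part $r>R$ is controlled by integrating (\ref{rad}) against $(1+r)^{-2}$.
\end{proof}

\section{Virial estimates for the massive field}

We write the equation for $u$ with the full Higgs field in the potential:
\begin{equation}\label{ueq}
\ddot u-u''+\Big(\phi^2+\frac2{r^2}\Big)u=G,\qquad
G=\frac{3(1-W^2)u-3Wu^2-u^3}{r^2}-(2\Phi+\vp)\vp W .
\end{equation}
By (\ref{pt}),
$$
r|G|\le Cr|y|+C\de r^{-1/2}|y|\quad(r\le1),\qquad
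r|G|\le C|u|/r+CW|v|\quad(r\ge1).
$$
Hence (\ref{hardy}) implies
\begin{equation}\label{G}
\|rG\|^2\le C(N_1+N_2+\de^2N_3).
\end{equation}

\subsection{Morawetz estimate}

In the first estimate the attractive force appears as an error term.

\begin{lemma}\label{lmor}
$N_3\le C(\de^2+N_1+N_2)$.
\end{lemma}

\begin{proof}
Let $X=1-(1+r)^{-1/4}$ and $\Lambda u=2Xu'+X'u$. Equation (\ref{ueq}) gives
$$
\frac d{dt}\int\dot u\,\Lambda u\,dr=\int\Big[-2X'u'^2+\frac12X'''u^2-\frac{4X}{r^3}u^2+2X\phi\phi'u^2+G\Lambda u\Big]dr .
$$
We have $|\int\dot u\,\Lambda u\,dr|\le C\de^2$ and $\iint2X'u'^2=N_3/2$. The second term on the right contributes at most $CN_1$, and the third is nonpositive.

Consider the fourth term. Over $r\ge1$ its integral is at most $C(N_1+\de^2)$, by (\ref{split}), (\ref{k}) and (\ref{force}) with $\sigma=0$. For $r\le1$ we have $X\le r$, $|\phi|\le Cr^{-1/2}$ and $|u|\le C\de r^{1/2}$. Hence
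$$
X|\phi\phi'|u^2\le Cu^2+C\de|u|\,(|v'|+|v|/r),
$$
and the integral over $r\le1$ is at most $C(N_1+N_2)$.

Finally, $\|r^{-1}\Lambda u\|^2\le CN_3$ by (\ref{hardy}). Using (\ref{G}), we arrive at
$$
N_3\le C(\de^2+N_1+N_2)+C(N_1+N_2+\de^2N_3)^{1/2}N_3^{1/2}.
$$
This proves the lemma for small $\de$.
\end{proof}

\subsection{Estimate of the attractive force}

In the second estimate the same force is the main term. It is essential that the constant in front of $\rho^{-1/4}$ does not depend on $\rho$, and that $K_\rho$ contains no derivatives.

\begin{lemma}\label{lrev}
For $\rho\ge4$,
\begin{equation}\label{rev}
N_1\le C\de^2+C(\rho^{-1/4}+\de)N+C_\rho(K_\rho N)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Take a fixed smooth function $\zeta_0$ with values in $[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\zeta(r)=\zeta_0(r-\rho)$ and $z=\zeta u$, extended by zero to $r\in\R$. Then
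$$
\ddot z-z''+\phi^2z=G_1+G_2,\qquad G_1=\zeta\Big(G-\frac{2u}{r^2}\Big),\qquad G_2=-2\zeta'u'-\zeta''u .
$$
The operator $Dz(r)=z(r+1)-z(r-1)$ is skew-symmetric and commutes with $\partial_r$. Hence $\int\dot z\,D\dot z\,dr=\int z''Dz\,dr=0$, and
$$
\frac d{dt}\int\dot z\,Dz\,dr=\int\big[\phi^2(r+1)-\phi^2(r)\big]z(r)z(r+1)\,dr+\int(G_1+G_2)Dz\,dr .
$$
The first integral on the right equals $\int2\phi\phi'\Theta\,dr$, where
$$
\Theta(r)=\int_{r-1}^rz(s)z(s+1)\,ds .
$$
The function $\Theta$ vanishes for $r\le\rho$. Since $|\int\dot z\,Dz\,dr|\le C\de^2$, we obtain from (\ref{split})
\begin{equation}\label{r1}
\iint2\phi k\,\Theta\le C\de^2+C\iint|\varrho||\Theta|+\iint|G_1||Dz|+\iint|G_2||Dz| .
\end{equation}

First we bound the left hand side from below. Put $d(r)=\int_{r-1}^{r+1}z'^2ds$. For $r-1\le s\le r$, both $z(s)$ and $z(s+1)$ differ from $z(r)$ by at most $d(r)^{1/2}$. Therefore $\Theta\ge\frac12z^2-3d$. Since $z'=\zeta u'+\zeta'u$ is supported in $r\ge\rho$,
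\begin{equation}\label{zp}
\iint r^{-3/2}z'^2\le C\rho^{-1/4}N_3+CK_\rho,\qquad
\iint r^{-2}z'^2\le C\rho^{-3/4}N_3+CK_\rho .
\end{equation}
The weight in $N_1$ is bounded by an absolute constant, and $z=u$ for $r\ge\rho+1$. So (\ref{phi}), (\ref{k}) and (\ref{zp}) give
\begin{equation}\label{r2}
\iint2\phi k\,\Theta\ge C^{-1}N_1-C\rho^{-1/4}N_3-CK_\rho .
\end{equation}

Now we bound the right hand side of (\ref{r1}). We have $|\Theta(r)|\le\frac12\int_{-1}^1u^2(r+\sigma)\,d\sigma$, so (\ref{force}) gives
$$
\iint|\varrho||\Theta|\le C\de(\de^2+N_1).
$$
Next, $\|rG_1\|\le CN^{1/2}$ by (\ref{G}), and $|Dz|^2\le2d$. Hence, by (\ref{zp}),
$$
\iint|G_1||Dz|\le CN^{1/2}\big(\rho^{-3/4}N_3+K_\rho\big)^{1/2}.
$$
The function $G_2$ is supported in $[\rho,\rho+1]$, where $Dz$ involves only the values of $u$ on $r\le\rho+2$. Thus
$$
\iint|G_2||Dz|\le C_\rho N^{1/2}K_\rho^{1/2}.
$$
We insert these bounds and (\ref{r2}) into (\ref{r1}). Since $K_\rho\le C_\rho N$, the result is (\ref{rev}).
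\end{proof}

\section{Asymptotic stability}

\begin{pro}\label{pN}
If $\de$ is sufficiently small, then $N\le C\de^2$ for all $T>0$.
\end{pro}

\begin{proof}
Lemmas \ref{lmor} and \ref{lrev} give
$$
N\le C(\de^2+N_2)+C(\rho^{-1/4}+\de)N+C_\rho(K_\rho N)^{1/2}.
$$
We fix $\rho$ large and take $\de$ small, so that $C(\rho^{-1/4}+\de)\le1/2$. Then
$$
N\le C(\de^2+N_2+K_\rho).
$$
By Proposition \ref{pFGR},
$$
N\le C_R\de^2+(C_R\de+Ce^{-R/2})N .
$$
Now we fix $R$ large and then decrease $\de$, so that the coefficient of $N$ on the right is at most $1/2$. None of these choices depends on $T$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
There exist $\de_0>0$ and $C>0$ with the following property. Let $Y(0)\in\cX$ and $\de=\|Y(0)\|_\cX\le\de_0$. Then (\ref{YMH}) has a unique global solution of the form (\ref{pert}) with this initial state, $\sup_t\|Y(t)\|_\cX\le C\de$, and the following assertions hold.
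\medskip\\
i) The integrated local energy estimate (\ref{ILED}) is valid.
\medskip\\
ii) The solution converges to the monopole in local energy norms: (\ref{AS}) holds for every $R>0$.
\medskip\\
iii) There exist $F^\pm\in L^2(\R)$ such that
$$
\int_0^\infty\Big(|\dot v(t,r)-F^\pm(r\mp t)|^2+|v'(t,r)\pm F^\pm(r\mp t)|^2\Big)dr\to0,\qquad t\to\pm\infty .
$$
\end{theorem}

\begin{proof}
Existence, uniqueness and the uniform bound are Proposition \ref{pglob}. By time reversal it suffices to consider $t\ge0$.
\medskip\\
{\it i)} Proposition \ref{pN} bounds all terms of (\ref{ILED}) except the one with $\dot u^2$. Let $\mu=(1+r)^{-2}$. By (\ref{ueq}),
$$
\int\mu\dot u^2dr=\frac d{dt}\int\mu u\dot u\,dr+\int\Big[\mu u'^2+\mu'uu'+\mu\Big(\phi^2+\frac2{r^2}\Big)u^2-\mu uG\Big]dr .
$$
We integrate in $t$ and use $\phi^2\le C(1+r^{-2})$, (\ref{hardy}) and (\ref{G}). This gives $\iint\mu\dot u^2\le C(\de^2+N)\le C\de^2$.
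\medskip\\
{\it ii)} Let $\chi$ be the cutoff from the proof of Proposition \ref{pFGR}. By (\ref{PQ}) and (\ref{pt}),
$$
e\le C\big(|\dot y|^2+|y'|^2+r^{-2}|y|^2+u^2\big).
$$
So part i) and (\ref{hardy}) show that $\int_0^{R+1}e\,dr$ is integrable in time. By (\ref{flux}), the function $\int\chi e\,dr$ and its derivative are then both integrable. Hence $\int\chi e\,dr\to0$. The function $\int_0^{R+1}|y|^2dr$ is integrable and Lipschitz in $t$, so it also tends to zero. Finally, (\ref{PQ}) gives
$$
\cD(\chi y)=\chi(P,Q)+\chi'y-\chi\Big(\vp u,\frac{u^2}{\sqrt2\,r}\Big).
$$
The first two terms tend to zero in $L^2$. The $L^2$ norm of the last one is at most $C\de\|\chi y\|_\cV$. For small $\de$, Lemma \ref{lco} therefore implies $\|\chi y\|_\cV\to0$. Since $|\dot y|^2\le e$, this proves (\ref{AS}).
\medskip\\
{\it iii)} By (\ref{char}) and (\ref{Ipm}), we have $|v_+(t,r)-v_+(0,r+t)|\le C\de/r$ for $r\ge1$. Hence
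$$
\limsup_{t\to\infty}\|v_+(t)\|_{L^2(R,\infty)}\le C\de R^{-1/2},\qquad R\ge1 .
$$
Together with part ii), this shows that $v_+(t)\to0$ in $L^2(\R_+)$.

The bound (\ref{Ipm}) for $I_-$ is uniform in $T$. So for almost every $s\in\R$ the function $v_-(t,s+t)$ has a limit $2F^+(s)$ as $t\to\infty$, and
$$
|v_-(t,r)-2F^+(r-t)|\le C\de/r,\qquad r\ge1 .
$$
Fatou's lemma gives $F^+\in L^2(\R)$. The $L^2$ norm of $v_-(t,r)-2F^+(r-t)$ over $r>R$ is at most $C\de R^{-1/2}$. Over $r<R$ both terms tend to zero in $L^2$. Thus the difference tends to zero in $L^2(\R_+)$. Since $2\dot v=v_++v_-$ and $2v'=v_+-v_-$, the theorem is proved.
\end{proof}

\begin{remark}\rm
In particular, the system (\ref{YMH}) has no time periodic or almost periodic solution near the monopole in $\cX$, except the monopole itself.
\end{remark}

\appendix

\section{The Cauchy problem}

We write (\ref{sys}) as
\begin{equation}\label{A1}
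\ddot y-y''+\frac2{r^2}y=H(y),\qquad H(y)=f-\Big(M-\frac2{r^2}\Big)y .
\end{equation}
The substitution $y=r^2\tilde y$ turns the left hand side into the radial wave operator in $\R^{1+5}$. For $0<T\le1$ put
$$
\|y\|_{Z}=\sup_{0\le t\le T}\|(y,\dot y)(t)\|_\cX+\|r^{-3/2}y\|_{L^2((0,T)\times\R_+)} .
$$
We use the energy inequality and the classical Morawetz inequality \cite{Mo} in five dimensions, which bounds $\iint|x|^{-3}|\tilde y|^2dx\,dt$ by the energy of a free wave. By Duhamel's formula, the solution of the linear equation with a given right hand side $H$ satisfies
$$
\|y\|_Z\le C\big(\|Y(0)\|_\cX+\|H\|_{L^1(0,T;L^2)}\big).
$$
Here the $L^2$ norm of $u$ is controlled by integrating $\dot u$ in time.

Let $y,\bar y$ lie in a ball of radius $b$ in $\cV$. By (\ref{pt}),
$$
|H(y)-H(\bar y)|\le C_b\,r^{-3/2}|y-\bar y|\quad(r\le1),\qquad
\|H(y)-H(\bar y)\|_{L^2(1,\infty)}\le C_b\|y-\bar y\|_\cV .
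$$
Hence, on the ball of radius $b$ in $Z$,
$$
\|H(y)-H(\bar y)\|_{L^1(0,T;L^2)}\le C_bT^{1/2}\|y-\bar y\|_Z .
$$
The contraction principle gives existence, uniqueness and continuous dependence, for a time which depends only on $\|Y(0)\|_\cX$.

Since $H(y)\in L^1(0,T;L^2)$, the linear energy identity holds:
$$
\frac d{dt}\int\Big(|\dot y|^2+|y'|^2+\frac2{r^2}|y|^2\Big)dr=2\int H(y)\cdot\dot y\,dr .
$$
The vector $H(y)$ is the gradient in $y$ of a polynomial with coefficients depending on $r$. By Fubini's theorem, the right hand side is the time derivative of twice the integral of this polynomial. The resulting conserved quantity is $\cE-1$.

\section{The negative part of $U$}

We prove (\ref{barg}). The potential $U$ is negative exactly when $r\coth r>3/2$, that is, for $r$ greater than some $r_1$. Since $\tanh1.2>0.8$ and $\tanh1.4<0.9$, we have $1.2<r_1<1.4$. By (\ref{bog}),
$$
-rU=-2(W^2)'-\frac{2W^2}r .
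$$
Further, $W$ is decreasing, $\sinh1.2>1.5$, and $W^2/r=r/\sinh^2r>4re^{-2r}$. Therefore
\begin{align*}
\int_{r_1}^\infty(-rU)\,dr&=2W^2(r_1)-2\int_{r_1}^\infty\frac{W^2}r\,dr
<2(0.8)^2-2\int_{1.4}^\infty4re^{-2r}dr\\
&=1.28-7.6\,e^{-2.8}<1.28-0.456<\frac56 ,
\end{align*}
where we used $e^{-2.8}>0.06$.

\end{document}
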